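# The subgroups $\mathrm{PSL}_2(p)$ of the complex simple Lie groups, and new maximal subgroups of $E_8$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a prime $p\ge7$ we classify the homomorphisms from $\mathrm{SL}_2(p)$ to a complex simple Lie group. Up to conjugacy they correspond to certain semisimple points on graded Slodowy slices. We deduce a complete list of the subgroups $\mathrm{PSL}_2(p)$ of $E_8(\mathbb C)$ with finite centralizer. There are 26 conjugacy classes, and for 18 of them the normalizer is a maximal closed subgroup. In particular, we construct maximal subgroups $\mathrm{PGL}_2(13)$, $\mathrm{PGL}_2(19)$ and $\mathrm{PSL}_2(29)$ of $E_8(\mathbb C)$ and of groups $E_8(q)$, and we show that $\mathrm{PSL}_2(7)$, $\mathrm{PSL}_2(11)$ and $\mathrm{PSL}_2(17)$ are never Lie primitive in $E_8(\mathbb C)$. Apart from published tables, the proofs use no machine computation.

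## 1 Introduction

By work of Borovik [Bo] and Liebeck–Seitz [LS1], classifying the maximal subgroups of a finite exceptional group comes down to determining a collection $\mathcal S$ of almost simple subgroups. Craven has done this for $F_4(q)$, $E_6(q)$ and ${}^2E_6(q)$ [Cr1], and has treated all but a few candidates in $E_7(q)$ [Cr2]. When the characteristic does not divide the order of the subgroup, a theorem of Larsen [GR1, Theorem A.12] turns the problem into one about the complex group. There one wants the *Lie primitive* finite subgroups, those lying in no proper closed subgroup of positive dimension.

Most of the known examples have socle $\mathrm{PSL}_2(q)$. They have been found one at a time, usually by solving polynomial equations on a computer, because nothing like character theory is available when the target is an exceptional group. This paper supplies a substitute when $q$ is prime, and applies it to $E_8$.

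**Theorem 1.1.** *Let $p\ge7$ be prime and let $\mathbf G=E_8(\mathbb C)$. The conjugacy classes of subgroups $H\cong\mathrm{PSL}_2(p)$ of $\mathbf G$ with finite centralizer are those in Tables 1 and 2. For those in Table 1, $C_{\mathbf G}(H)=1$ and $N_{\mathbf G}(H)$ is a maximal closed subgroup of $\mathbf G$. Those in Table 2 lie in the maximal-rank subgroup shown.*

| $p$ | Types | No. classes | $N_{\mathbf G}(H)$ |
|---|---|---|---|
| 61 | $E_8$ | 1 | $\mathrm{PSL}_2(61)$ |
| 41 | $E_8,\ E_8(a_1),\ E_8(a_2)$ | 3 | $\mathrm{PSL}_2(41)$ |
| 31 | $E_8,\ E_8(a_3),\ E_8(a_4)$ | 3 | $\mathrm{PGL}_2(31)$ |
| 31 | $E_8(a_1),\ E_8(a_2)$ | 2 | $\mathrm{PSL}_2(31)$ |
| 29 | $E_8(a_1),\ E_8(a_2),\ E_8(a_3)$ | 3 | $\mathrm{PSL}_2(29)$ |
| 19 | $E_8(a_3),\ E_8(a_4),\ E_8(b_5)$ | 3 | $\mathrm{PGL}_2(19)$ |
| 13 | $E_8(a_5),\ E_8(b_6),\ D_5+A_2$ | 3 | $\mathrm{PGL}_2(13)$ |

*Table 1: Subgroups with trivial centralizer. The type is a nilpotent orbit, defined below, and there is one class of each listed type.*

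| $p$ | Types | No. classes | Overgroup |
|---|---|---|---|
| 29 | $E_8(a_4)$ | 1 | $D_8$ |
| 19 | $E_8(a_6)$ | 1 | $A_8$ |
| 17 | $E_8(a_4),\ E_8(a_5),\ E_8(b_6)$ | 3 | $D_8$ |
| 17 | $E_8(a_6)$ | 1 | $A_8$ |
| 11 | $E_8(a_7)$ | 1 | $A_4A_4$ |
| 7 | $E_8(a_7)$ | 1 | $D_8$ |

*Table 2: Subgroups with finite non-trivial centralizer.*

**Corollary 1.2.** *Let $N$ be one of the groups below, let $r\ge7$ be a prime not dividing $|N|$, and let $q>1$ be the least power of $r$ satisfying the given condition. Then Table 1 yields three conjugacy classes of maximal subgroups of $E_8(q)$ isomorphic to $N$.*

1. *$N=\mathrm{PGL}_2(13)$, and $q\equiv\pm1\bmod 7$.*
2. *$N=\mathrm{PGL}_2(19)$, and $q\equiv\pm1\bmod 9$.*
3. *$N=\mathrm{PSL}_2(29)$, $q\equiv\pm1\bmod 7$, and $q$ is a square modulo $29$.*

We now state the general classification. Let $\mathbf G$ be a complex simple group with Lie algebra $\mathfrak g$. Let $p\ge7$ be prime, with $p\nmid n$ if $\mathbf G$ has type $A_{n-1}$. Since $\mathrm{SL}_2(p)$ is its own universal cover, the isogeny type of $\mathbf G$ is irrelevant. We take $\mathbf G$ to be $\mathrm{SL}(V)$, $\mathrm{Sp}(V)$, $\mathrm{SO}(V)$, or an adjoint exceptional group with $V=\mathfrak g$. Let $\mathrm{pr}:\mathrm{End}(V)\to\mathfrak g$ be the orthogonal projection for the trace form.

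Fix a primitive $p$th root of unity $\zeta$ and a faithful character $\omega$ of $\mathbb F_p^\times$, and put $\omega(0)=0$. If $v\in\mathbf G$ and $v^p=1$, let $\ell(v)$ be the image under $\mathrm{pr}$ of the operator acting as $\omega(j)$ on the $\zeta^j$-eigenspace of $v$. The elements $\ell(v)$ form a finite union $\mathcal P$ of semisimple orbits, one for each class of $v$.

A homomorphism $\varphi:\mathrm{SL}_2\to\mathbf G$ gives a triple $(e,h,f)$, a cocharacter $\tau$, and a grading $\mathfrak g=\bigoplus\mathfrak g(j)$ with $e\in\mathfrak g(2)$. Its *height* is the largest $j$ with $\mathfrak g(j)\neq0$. Put
$$S_\varphi=e+\mathfrak g^f(3-p)+\mathfrak g^f(4-2p).$$

**Theorem 1.3.** *There is a bijection between*

- *conjugacy classes of homomorphisms $\rho:\mathrm{SL}_2(p)\to\mathbf G$, and*
- *conjugacy classes of pairs $(\varphi,x)$, where $\varphi$ has height at most $2p-2$ and $x\in S_\varphi\cap\mathcal P$.*

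*It has the following properties.*

1. *Up to conjugacy, $\rho$ maps the cyclic subgroups of order $p\pm1$ as $\tau$ maps $\mu_{p\pm1}$.*
2. *The element $x$ is conjugate to $\ell(\rho(u))$, where $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.*
3. *The outer automorphism of $\mathrm{SL}_2(p)$ changes the sign of the component of $x$ in $\mathfrak g(3-p)$.*

We call the orbit of $e$ the *type* of $\rho$. The homomorphism factors through $\mathrm{PSL}_2(p)$ exactly when its type is even.

Some history will place these results. Kostant conjectured that $\mathrm{PSL}_2(2h+1)$ embeds in the adjoint group whenever $2h+1$ is a prime power, $h$ being the Coxeter number. Cohen, Griess and Lisser settled $\mathrm{PSL}_2(61)<E_8$ by computer [CGL]. Serre [Ser] treated the primes $h+1$ and $2h+1$ by lifting the principal homomorphism from characteristic $p$. Griess and Ryba computed the embeddings of $\mathrm{PGL}_2(31)$ and $\mathrm{PSL}_2(41)$ [GR1, GR2], and Litterick listed the feasible characters of all candidates [Li]. The prime $5$ was dealt with by Lusztig [Lu]. Gross related Kostant's and Serre's subgroups to rigid local systems [Gr], which suggests the appearance of graded Lie algebras here. Craven has announced work on $E_8$, but we know of no published construction of the subgroups in Corollary 1.2.

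Our strategy extends Serre's. We show that every homomorphism, suitably reduced modulo $p$, comes from one of Seitz's good $A_1$ subgroups. Lifting such a homomorphism is a problem about the Borel subgroup of $\mathrm{SL}_2(p)$ alone, and the slice $S_\varphi$ solves that problem. We do not treat $\mathrm{PSL}_2(p^a)$ for $a>1$, or other socles, so the determination of $\mathcal S$ for $E_8(q)$ remains incomplete.

Section 2 contains preliminaries. Section 3 works in characteristic $p$, and Section 4 proves Theorem 1.3. Section 5 gives methods for counting points on the slices, and Section 6 applies them to $E_8$. The last section checks for overgroups.

## 2 Notation and preliminaries

Write $\Gamma=\mathrm{SL}_2(p)$, $m=(p-1)/2$, and $u(\xi)=\left(\begin{smallmatrix}1&\xi\\0&1\end{smallmatrix}\right)$. Let $U=\langle u\rangle$, let $T$ be the diagonal subgroup of $\Gamma$, and let $B=UT$.

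Let $k=\overline{\mathbb F}_p$, with ring of Witt vectors $\Lambda$. Let $K=\mathbb C_p$, with integers $\mathcal O$ and maximal ideal $\mathfrak m$. We identify $\mathbb C$ with $K$ so that $\omega$ is the Teichmüller character, and regard $\mathbf G$ as a split group over $\Lambda$. The prime $p$ is very good and the trace form is non-degenerate modulo $p$, so $\mathrm{pr}$ is defined over $\Lambda$. Centralizers in $\mathbf G_k$ are smooth [BMRT1]. For a cocharacter $a$, let $|a|^2$ be the sum of the squares of its weights on $V$.

We use Serre's notions of $\mathbf G$-irreducible and $\mathbf G$-completely reducible ($\mathbf G$-cr) subgroup. A homomorphism $\Gamma\to\mathbf G(k)$ has $\mathbf G$-cr image if and only if its orbit is closed [BMR].

### 2.1 Optimal homomorphisms

A homomorphism $\varphi:\mathrm{SL}_2\to\mathbf G_k$ is *optimal* if $\tau$ is associated with $e$. We use the following facts from [Se, Mc, Pr, So].

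**(a)** A homomorphism is optimal if and only if its height is at most $2p-2$, and it is then determined by $e$ and $\tau$. Classes of optimal homomorphisms correspond, through $\tau$, to classes of complex homomorphisms of height at most $2p-2$. They also correspond, through $\varphi(u)$, to classes of elements of $\mathbf G(k)$ of order dividing $p$.

**(b)** There is an equivariant isomorphism $\varepsilon$ from the nilpotent to the unipotent variety such that $\varphi(u(\xi))=\varepsilon(\xi e)$ for all optimal $\varphi$.

**(c)** The cocharacters associated with $e$ form a torsor under $R_u(C_{\mathbf G}(e))$. They are optimal in Kempf's sense: if all weights of $e$ for a cocharacter $a$ are at least $2c>0$, then $|a|\ge c|\tau|$. The map $\operatorname{ad}e:\mathfrak g(j)\to\mathfrak g(j+2)$ is injective for $j<0$ and surjective for $j\ge0$.

**(d)** If $\varphi$ is optimal then $\mathfrak g$ is a tilting $\mathrm{SL}_2$-module and the image of $\varphi$ is $\mathbf G$-cr. Its centralizer is reductive, with the same component group as in characteristic $0$.

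By (b), any Borel subgroup containing $\varphi(u)$ contains every $\varphi(u(\xi))$, and these elements have the same centralizer for $\xi\neq0$. Thus $\varphi(\Gamma)$ and $\varphi(\mathrm{SL}_2)$ lie in the same parabolic subgroups and have the same centralizer. In particular, $\varphi(\Gamma)$ is $\mathbf G$-cr.

By (d), $H^i(\mathrm{SL}_2,\mathfrak g)=0$ for $i>0$. Hence $\varphi$ lifts to $\Lambda$, since the functor of homomorphisms is representable [SGA3, XXIV.7.2]. The centralizer $C$ of the lift is smooth over $\Lambda$, with $C^\circ$ reductive and $C/C^\circ$ finite étale.

### 2.2 Tubes

If $X$ is a $\Lambda$-scheme of finite type and $x\in X(k)$, the *tube* $]x[$ is the rigid analytic space of $\mathcal O$-points reducing to $x$. A morphism that is smooth at $x$ identifies $]x[$ with the product of the tube of the image point and an open polydisc.

**Lemma 2.1.** *Let $R$ be $\mathbf G$ or $C$, acting on an affine $\Lambda$-scheme $X$, and let $Y\subseteq X_K$ be a finite union of closed orbits.*

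1. *Two points of $X(k)$ with closed orbits, whose tubes meet the same $R(K)$-orbit, are conjugate.*
2. *If $x\in X(k)$ has closed orbit, then the orbits in $Y$ meeting $]x[$ correspond bijectively to the orbits of the stabilizer $R(k)_x$ on $\pi_0(Y\cap\,]x[)$.*

*Proof.* Embed $X$ equivariantly in a representation. Suppose that $y$ and $y'$ are $R(K)$-conjugate $\mathcal O$-points whose reductions have closed orbits. By the Cartan decomposition, after moving each by $R(\mathcal O)$ we have $y'=\nu(z)y$, with $\nu$ a cocharacter and $z\in\mathfrak m$.

The reduction $\bar y$ has only non-negative $\nu$-weights, $\bar y'$ has only non-positive ones, and they have the same component $y_0$ of weight $0$. Thus $y_0$ is in both closed orbits, which proves (1).

By [BMRT2, Theorem 3.3], an element of $R_u(P_\nu)(k)$ takes $\bar y$ to $y_0$. Lift it to $v\in R_u(P_\nu)(\mathcal O)$, and replace $y$ by $vy$ and $y'$ by $\nu(z)v\nu(z)^{-1}y'$. This does not change $\bar y'$. Doing the same on the other side, we reach $\bar y=\bar y'=y_0$. The annulus $\{\nu(w)y:|z|\le|w|\le1\}$ now joins $y$ to $y'$ inside $]y_0[$.

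Conversely, a connected subset of $Y$ lies in one orbit. Finally, the kernel of $R(\mathcal O)\to R(k)$ is a polydisc, so it acts trivially on components. This gives (2). ∎

### 2.3 The logarithm

Define an equivariant morphism $L:\mathbf G\to\mathfrak g$ over $\Lambda$ by
$$L(g)=-\sum_{a=1}^{p-1}\omega(a)^{-1}\,\mathrm{pr}(g^a).$$
If $v^p=1$ then $L(v)=\gamma\,\ell(v)$, where $\gamma=-\sum\omega(a)^{-1}\zeta^a$ is a non-zero element of $\mathfrak m$. Clearly $\ell(v^a)=\omega(a)\ell(v)$.

**Lemma 2.2.**

1. *Let $v=\lambda(\zeta)$, with $\lambda$ a cocharacter of a split maximal torus. Then $\ell(v)$ is integral and reduces to $d\lambda$. The elements $v$, $\ell(v)$ and $d\lambda$ are annihilated by the same roots. The map $\ell$ is injective.*
2. *If $\varphi$ is optimal, then $L$ is an isomorphism from $]\varphi(u)[$ to $]e[$. It matches the solutions of $v^p=1$ with the points of $\gamma\mathcal P$.*

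*Proof.* Modulo $p$ the differential of $L$ at $1$ is the identity. The Jacobian is a class function, so $L$ is étale at every unipotent element of $\mathbf G(k)$, and is injective on its tube.

(1) The congruence holds because $\omega(j)\equiv j$. So a root annihilating $\ell(v)$ annihilates $d\lambda$, and hence $v$. The converse follows from equivariance. If $\ell(v)=\ell(v')$ then $v$ and $v'$ lie in a common maximal torus. They lie in the tube of its identity, so they are equal.

(2) Write $\varphi(u(\xi))=\sum\xi^je^{(j)}$ over $k$. Then $L(\varphi(u))$ is the sum of the $\mathrm{pr}(e^{(j)})$ with $j\equiv1\bmod(p-1)$. These have weight $2j$, so only $e$ survives. This gives the isomorphism.

Suppose that $v\in\,]\varphi(u)[$ and $L(v)=L(v_0)$ with $v_0^p=1$. By injectivity on the tube, elements near $1$ that centralize $L(v)$ also centralize $v$. Hence $v$ and $v_0$ lie in a common maximal torus. Their eigenvalues are congruent to $1$, so $v=v_0$ as before. ∎

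## 3 Homomorphisms in defining characteristic

Results like the next are known for classical groups and for large $p$ [ST], and see [Cr3] for $F_4$, $E_6$ and $E_7$. We need every $p\ge7$, so we give a uniform proof.

**Proposition 3.1.** *Every homomorphism $\rho:\Gamma\to\mathbf G(k)$ with $\mathbf G$-cr image is the restriction of an optimal homomorphism.*

We work over $k$, and may assume that $\rho$ is non-trivial. Choose a Levi subgroup in which $\rho(\Gamma)$ is irreducible, and let $M$ be its derived subgroup. We shall attach to $\rho$ a vector bundle on a projective threefold, and show that this bundle is trivial.

**The local model.** Write $\rho(u)=\varepsilon(e)$. Both $\rho(T)$ and the connected centre of the Levi subgroup normalize the line $ke$. They generate a diagonalizable group, so by (c) they fix a cocharacter $\tau$ associated with $e$.

The corresponding optimal homomorphism $\varphi$ takes values in $M$ and agrees with $\rho$ on $U$. For $s\in T$, the element $\rho(s)\varphi(s)^{-1}$ fixes $e$ and $\tau$, so it centralizes $\varphi$.

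**Construction of the bundle.** Let $F$ be the Frobenius map, let $n=p^2-1$, and put
$$Z=\{(X,t)\in M_2\times\mathbb A^1:\det X=t^{2n}\}\setminus\{0\}.$$
The group $\mathrm{SL}_2\times\mathbb G_m$ acts on this smooth variety by
$$(g,z)(X,t)=(z^ngXF(g)^{-1},\,zt).$$
There are three orbits, of codimensions $0$, $1$ and $2$. The last two contain the matrix units $E_{11}$ and $E_{21}$, respectively.

By Lang's theorem, $(g,t)\mapsto(t^ng^{-1}F(g),t)$ identifies the open orbit $t\neq0$ with $(\Gamma\backslash\mathrm{SL}_2)\times\mathbb G_m$. So $\rho$ defines an equivariant vector bundle $\mathcal E$ there. Its sections are the $V$-valued functions $\sigma$ with $\sigma(sg,t)=\rho(s)\sigma(g,t)$ for $s\in\Gamma$.

To extend $\mathcal E$, let $\mathbf B^-$ be the lower triangular subgroup of $\mathrm{SL}_2$, and consider
$$\Omega=\mathbb A^1\times\mathbf B^-\times\mathbb A^1\to Z,\qquad(\xi,y,t)\mapsto\big(y^{-1}\mathrm{diag}(1,t^{2n})\,u(\xi)F(y),\,t\big).$$
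This is étale because $dF=0$. Put $\lambda(t)=\mathrm{diag}(t^{p+1},t^{-p-1})$. The substitutions
$$g=\lambda(t)^{-1}u(x)y,\qquad\xi=x^p-t^{2n}x$$
identify the part $t\ne0$ of $\Omega$ with an open subset of $(U\backslash\mathrm{SL}_2)\times\mathbb G_m$. The group $T$ acts freely on $\Omega$, and $\Omega/T\to Z$ is injective on $t=0$.

The functions $g\mapsto\varphi(g)v$, for $v\in V$, trivialize $\mathcal E$ on this part of $\Omega$, and $T$ preserves the space that they form. We use them to extend $\mathcal E$ over the generic point of the divisor $t=0$. Thus $\sigma$ is regular there exactly when $\varphi(g)^{-1}\sigma(g,t)$ is regular at $t=0$ for $g=\lambda(t)^{-1}g'$ with $g'$ generic. This condition is invariant under $\mathrm{SL}_2\times\mathbb G_m$.

The reflexive extension of $\mathcal E$ to $Z$ is equivariant. It is locally free, since its singular locus is invariant and has codimension at least $3$. Its $M$-structure also extends, since $\mathrm{GL}(V)/M$ is affine.

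**A lower bound for the second Chern character.** Consider the one-parameter subgroups
$$\lambda_\pm(z)=\big(\mathrm{diag}(z^{p\pm1},z^{-(p\pm1)}),\,z\big),$$
and the Frobenius kernel $U_1$ of $\{u(\xi)\}$. Both $\lambda_+$ and $U_1$ fix $E_{11}$. By construction they act on the fibre there through $\varphi$. The subgroup $\lambda_-$ fixes $E_{21}$, and scales $E_{11}$ by $z^{2(p-1)}$.

All three groups preserve the plane spanned by $E_{11}$ and $E_{21}$. The restriction of $\mathcal E$ to the punctured plane extends over the origin as an equivariant $M$-bundle. Trivialize it on the line $kE_{11}$, equivariantly for the torus generated by $\lambda_\pm$. Then $\lambda_-$ acts through a cocharacter $a$ of $M$. Since $\lambda_-$ fixes $kE_{21}$ pointwise, $a$ also gives its weights at $E_{21}$.

The group $U_1$ fixes $kE_{11}$ pointwise. Its Lie algebra therefore gives a polynomial family of endomorphisms $e(w)$ over this line, with $e(1)=e$. Equivariance says that
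$$\operatorname{Ad}a(z)\,e=z^{2(p-1)}\,e(z^{2(p-1)}).$$
So the $a$-weights of $e$ are at least $2(p-1)$, and (c) gives $|a|\ge(p-1)|\tau|$.

The divisor $t=0$ is the cone over $Q=\mathbb P^1\times\mathbb P^1$. Decomposing under $\mu_n\le\mathbb G_m$, we regard $\mathcal E$ there as a sum of fractional twists of bundles on $Q$. The diagonal torus of $\mathrm{SL}_2$ has four fixed points on $Q$. The product of the tangent weights is $-4p$ at $E_{11}$ and $E_{22}$, and $4p$ at $E_{21}$ and $E_{12}$. Bott's residue formula gives
$$\int_Q\mathrm{ch}_2(\mathcal E)=\frac1{4p}\left(\frac{|a|^2}{(p-1)^2}-|\tau|^2\right)\ge0.\tag{3.1}$$

**Semistability.** Adjoin $n$th roots of four general linear coordinates of $X$. This gives a flat $\mu_n^4$-cover of $Z$, which is the cone over a smooth hypersurface $Y\subset\mathbb P^4$. The bundle $\mathcal E$ gives a bundle $\mathcal E_Y$ on $Y$ with trivial determinant.

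Suppose that $\mathcal E_Y$ is not semistable. Its maximal destabilizing subsheaf is unique, so it comes from an $\mathrm{SL}_2\times\mathbb G_m$-stable subsheaf of $\mathcal E$. It therefore comes from a $\Gamma$-submodule $V'$ of $V$.

A generator $v$ of $\det V'$ is fixed by $\Gamma$, and defines a section of the determinant that does not vanish for $t\ne0$. The degree is a positive multiple of its order along $t=0$, and hence of the least $\tau$-weight of $v$. Thus $\tau(t)v\to0$ as $t\to0$. By [Ke], the stabilizer of $v$ lies in a proper parabolic subgroup of $M$, a contradiction.

Frobenius pull-back replaces $\varphi$ by $\varphi F$ and leaves $\rho$ unchanged. So the same argument shows that $\mathcal E_Y$ is strongly semistable.

**Triviality.** By Bogomolov's inequality for strongly semistable sheaves [La], $\mathrm{ch}_2(\mathcal E_Y)$ has non-positive degree. By (3.1) its degree is zero. The Frobenius pull-backs of $\mathcal E_Y$ are thus semistable bundles of fixed rank, with $c_1=0$ and $\deg c_2=0$. They form a bounded family [La, Theorem 4.4].

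They are defined over a fixed finite field, so two of them are isomorphic. By [LSt], one of them is then trivialized by a finite étale cover. A smooth hypersurface of dimension $3$ is simply connected, so that pull-back is trivial. Also $H^0(Y,\Omega^1_Y)=0$, so a trivial bundle has only the trivial connection. Cartier descent shows that $\mathcal E_Y$ is trivial.

Each factor of $\mu_n^4$ acts trivially on the fibres over its ramification divisor, and so acts trivially on the global sections. Hence $\mathcal E$ is trivialized by its space $\Sigma$ of $\mathbb G_m$-invariant sections.

Evaluation at $1$ identifies $\Sigma$ with $V$. Right translation then gives a representation $\psi$ of $\mathrm{SL}_2$ on $V$, with $\sigma(g)=\psi(g)\sigma(1)$ for $\sigma\in\Sigma$. It extends $\rho$. In this trivialization the $M$-structure is a morphism from $Y$ to an affine variety, and so is constant. Thus $\psi$ takes values in $M$.

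Finally, $\varphi(\lambda(t))\psi(\lambda(t))^{-1}$ is regular and invertible at $t=0$. So the cocharacters of $\varphi$ and $\psi$ define the same filtration of $V$, and they become equal on conjugating $\psi$ by an element of $R_u(P_\tau)$. This conjugation does not alter the leading term $e$ of $\rho(u)-1$. Hence $\psi$ is optimal. ∎

## 4 Lifting to characteristic 0

Fix an optimal $\varphi$, lifted to $\Lambda$, with centralizer $C$. Put
$$\mathfrak g_i=\bigoplus_{j\equiv2i\bmod(p-1)}\mathfrak g(j),\qquad\mathbf G_0=C_{\mathbf G}(\tau(\mu_{p-1})).$$
Let $\mathbf U^-\le\mathbf G_0$ be the unipotent subgroup with Lie algebra $\mathfrak g(1-p)\oplus\mathfrak g(2-2p)$. It acts on
$$A=e+\mathfrak g(3-p)+\mathfrak g(4-2p).$$

Choose a graded $\Lambda$-complement $\mathfrak v$ to $[\mathrm{Lie}\,\mathbf U^-,e]$ in $A-e$. By (c), the map $\mathbf U^-\times(e+\mathfrak v)\to A$ is an isomorphism, and $\mathbf G_0\times(e+\mathfrak v)\to\mathfrak g_1$ is smooth at $(1,e)$. Write $S=A/\mathbf U^-\cong e+\mathfrak v$. The group $C$ acts on $S$, and over $K$ we may identify $S$ with $S_\varphi$.

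The formula $z*y=z\operatorname{Ad}\tau(z^{-1/2})y$ defines an action of $\mathbb G_m$ on $S$. It commutes with $C$, and contracts $S$ to $e$ with weights $m$ and $2m$.

**Lemma 4.1.** *Let $y\in A(k)$ satisfy $y^{[p]}=cy$ with $c\in k$. Then*
$$\{z\in\mathfrak g_0:[z,y]\in\mathfrak g(\le2)\}=\mathfrak g_0^y+\mathfrak g_0(\le0).\tag{4.1}$$
*Consequently the $C$-orbit of $y$ is open in $\mathbf Gy\cap S$. If $c=0$, its closure contains $e$.*

*Proof.* Let $z$ belong to the left side, with top component $z_j$ of weight $j>0$. Then $j\ge p-1$ and $[e,z_j]=0$. A tilting summand of $\mathfrak g$ with a weight $j\ge p-1$ is free over $k[e]/(e^p)$. So $z_j=(\operatorname{ad}e)^{p-1}z'$ for some $z'\in\mathfrak g(j-2p+2)$.

The element $((\operatorname{ad}y)^{p-1}-c)z'$ lies in $\mathfrak g_0^y$ and has top component $z_j$. Subtracting it and using induction proves (4.1).

By (4.1), the tangent space to $\mathbf Gy\cap A$ at $y$ is $[\mathrm{Lie}(C\mathbf U^-),y]$. This gives openness. If $c=0$ then $\mathbf Gy$ is a cone, so $\mathbb G_m$ acts on $\mathbf Gy\cap S$. Being connected, it preserves each of the finitely many $C$-orbits there. ∎

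**Lemma 4.2.** *Every $C(K)$-orbit in $S(K)\cap\mathcal P$ is open and closed, and contains a point of $S(\mathcal O)$.*

*Proof.* Let $x_0=\ell(\lambda(\zeta))$ be as in Lemma 2.2. Let $\mathfrak n$ be the nilradical of a parabolic subalgebra whose Levi factor is the centralizer of $x_0$. Suppose that $y\in\mathfrak g(\mathcal O)$ is $\mathbf G(K)$-conjugate to $zx_0$, with $0\neq z\in\mathcal O$. By the Iwasawa decomposition, $y$ is $\mathbf G(\mathcal O)$-conjugate into $zx_0+\mathfrak n(\mathcal O)$.

If $z=1$ then $y$ is $\mathbf G(\mathcal O)$-conjugate to $x_0$, because the roots of $\mathfrak n$ take unit values on $x_0$. So $\bar y^{[p]}=\bar y$. If $z\in\mathfrak m$ then $\bar y$ is conjugate into $\mathfrak n(k)$. It is then a limit of conjugates of $c\bar x_0$ as $c\to0$, so $\bar y^{[p]}=0$.

Now let $y\in S(K)\cap\mathcal P$ have closed $C$-orbit. By Seshadri's theorem [Ses], $\Lambda[S]^C$ is finitely generated, and a closed orbit on which the invariants are integral contains an integral point.

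Suppose that the invariants of $y$ are not all integral. Choose $z\in\mathfrak m$ so that a set of homogeneous generators of positive degree is integral on $z*y$, with not all values in $\mathfrak m$. An integral conjugate of $z*y$ then has a reduction $\bar y$ with $\bar y^{[p]}=0$, whose orbit closure avoids $e$. This contradicts Lemma 4.1.

We may therefore assume that $y\in S(\mathcal O)$. Then $\mathfrak g_0^y$ is a direct summand whose formation commutes with reduction. Identity (4.1) holds modulo $\mathfrak m$, so it holds over $K$ by semicontinuity of rank. Hence the orbit of $y$ is open. Every orbit has a closed orbit in its closure, so all orbits are closed and open. ∎

*Proof of Theorem 1.3.* A homomorphism $\Gamma\to\mathbf G(K)$ is conjugate into $\mathbf G(\mathcal O)$ [Ser, Proposition 8]. If its reduction lies in $P_\nu$, then conjugating by $\nu(z)$, with $z$ of small positive valuation, replaces the reduction by its projection to the Levi subgroup. So we may assume that the reduction is $\mathbf G$-cr. By Proposition 3.1 it is $\varphi|_\Gamma$ for an optimal $\varphi$. The class of $\varphi$ is unique, by Lemma 2.1(1) and (a).

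Fix $\varphi$, and consider the following five spaces.

- $X_1$ is the tube of $\varphi|_\Gamma$ in $\mathrm{Hom}(\Gamma,\mathbf G)$.
- $X_2$ is the tube of $\varphi|_B$ in $\mathrm{Hom}(B,\mathbf G)$.
- $X_3\subseteq X_2$ consists of the maps sending $\mathrm{diag}(a,a^{-1})$ to $\tau(\omega(a))$ for all $a$.
- $X_4$ is the intersection of $\gamma\mathcal P$ with the tube of $e$ in $\mathfrak g_1$.
- $X_5$ is the intersection of $\gamma\mathcal P$ with the tube of $e$ in $S$.

The Sylow subgroup $U$ has order $p$ and normalizer $B$, so restriction $H^i(\Gamma,\mathfrak g)\to H^i(B,\mathfrak g)$ is bijective for $i\ge1$. Injectivity on $H^2$ and surjectivity on $H^1$ show that $\mathrm{Hom}(\Gamma,\mathbf G)\to\mathrm{Hom}(B,\mathbf G)$ is smooth at $\varphi|_\Gamma$. So $X_1$ is the product of $X_2$ and a polydisc.

Since $p\nmid|T|$, the space $X_2$ is likewise the product of $X_3$ and a polydisc. By Lemma 2.2, the map $\rho\mapsto L(\rho(u))$ identifies $X_3$ with $X_4$. Indeed, the relations
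$$\tau(\omega(a))\,\rho(u)\,\tau(\omega(a))^{-1}=\rho(u)^{a^2}$$
say exactly that $L(\rho(u))\in\mathfrak g_1$. The smoothness of $\mathbf G_0\times(e+\mathfrak v)\to\mathfrak g_1$ gives $\pi_0(X_4)=\pi_0(X_5)$.

We obtain a $C(k)$-equivariant bijection $\pi_0(X_1)\to\pi_0(X_5)$. The variety $\mathrm{Hom}(\Gamma,\mathbf G)_K$ is a finite union of closed orbits, and the stabilizer of $\varphi|_\Gamma$ is $C(k)$. Apply Lemma 2.1(2) to both ends, using Lemma 4.2. The classes of homomorphisms with reduction $\varphi|_\Gamma$ correspond to the $C(K)$-orbits in $S(K)\cap\gamma\mathcal P$ that meet the tube of $e$.

This set is $\gamma*(S(K)\cap\mathcal P)$, and all of its orbits meet the tube by Lemma 4.2. We therefore have the bijection.

Property (2) holds by construction. Property (1) holds because a homomorphism from a $p'$-group is determined up to conjugacy by its reduction. For (3), the outer automorphism is induced by $\mathrm{diag}(a^{1/2},a^{-1/2})$, with $a\in\mathbb F_p$ a non-square. Composing it with conjugation by $\tau(\omega(a)^{-1/2})$ gives a map of $X_3$ to itself. This acts on $X_4$ as $\omega(a)*$, and $\omega(a)^m=-1$. ∎

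The proof tells us how to recognize the type. If a reduction of $\rho$ is the restriction of an algebraic homomorphism of height at most $2p-2$, then that homomorphism gives the type. If the type is distinguished, then $\Gamma$ has no fixed points on $\mathfrak g_k$, so $\rho$ has finite centralizer.

## 5 Techniques for counting

From now on we work over $\mathbb C$, and $e$ is even. We write $H=\rho(\Gamma)$, and write $u$ for $\rho(u)$. Let $t$ and $s$ generate the images of the tori of orders $p-1$ and $p+1$. The element $u$ is *semirational*: it is conjugate to $u^a$ for every non-zero square $a$ modulo $p$.

Let $b_n$ be the number of irreducible $\mathrm{SL}_2$-summands of $\mathfrak g$ of dimension at least $n$, and put
$$N_p(e)=b_1+b_p+b_{p+2}+b_{2p-1}.$$

**Lemma 5.1.** *We have $\dim\mathfrak g^H=N_p(e)-(\dim\mathfrak g-\dim\mathfrak g^u)/m$.*

*Proof.* The group $\mathrm{PSL}_2(p)$ is partitioned by $p+1$ subgroups of order $p$, $p(p+1)/2$ cyclic subgroups of order $m$, and $p(p-1)/2$ of order $m+1$. Summing the character of $\mathfrak g$ gives the formula with $(\dim\mathfrak g^t+\dim\mathfrak g^s)/2$ in place of $N_p(e)$. By Theorem 1.3(1),
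$$\dim\mathfrak g^t=b_1+2b_p+2b_{2p-1},\qquad\dim\mathfrak g^s=b_1+2b_{p+2}.\qquad∎$$

**Proposition 5.2.** *Let $u$ be semirational of order $p$. Let $e$ have height at most $2p-2$, and suppose that $\dim\mathfrak g^e=\dim\mathfrak g^u$. There is at most one class of homomorphisms of type $e$ with this class of $u$.*

*Such a class exists if $e$ is a Richardson element for the Levi subgroup $C_{\mathbf G}(u)^\circ$, and its component group $A(e)$ in the adjoint group is trivial. It also exists if $e$ is such a Richardson element, $|A(e)|=2$, and $u$ is rational.*

*Proof.* The orbit of $\ell(u)$ meets the full slice $e+\mathfrak g^f$ exactly when $e$ lies in its sheet, that is, when $e$ is Richardson. The intersection is then a single $A(e)$-orbit, by Katsylo's theorem [Ka].

As $u$ is semirational, $\mu_m$ acts on this intersection by $*$, and its fixed points are the points in $S_\varphi$. If $u$ is rational then the action extends to $\mu_{2m}$, so $\mu_m$ acts trivially on a set with at most two elements. ∎

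With $e$ regular, this recovers the embeddings of Kostant and Serre for $p=2h+1$ and $p=h+1$.

We also use a theorem of Reeder [Re]. An inner automorphism of order $n$ has fixed space of dimension at least $|\Phi|/n$, where $\Phi$ is the root system. Equality holds only if it comes from a regular elliptic element of the Weyl group $W$. If $t$ attains equality, we call it *stable*. Then $\mathfrak g_1$ contains regular semisimple elements, and $\mathbb C[\mathfrak g]^{\mathbf G}$ restricts onto $\mathbb C[\mathfrak g_1]^{\mathbf G_0}$ [Pa, RLYG].

**Lemma 5.3.** *Let $\mathbf G=E_8$, let $t$ be stable, and let $x\in\mathfrak g_1\cap\mathcal P$. Let $P\le\mathbf G_0$ be the parabolic subgroup with Lie algebra $\mathfrak g_0(\le0)$. If*
$$\mathcal H=\{gP\in\mathbf G_0/P:\ g^{-1}x\in\mathfrak g(\le2)\}$$
*is irreducible, then $\mathbf Gx\cap S_\varphi$ contains at most one $C$-orbit.*

*Proof.* Stability gives $\mathbf Gx\cap\mathfrak g_1=\mathbf G_0x$, and by hypothesis $\mathbf G_0x\cap\mathfrak g(\le2)$ is irreducible. The $C_{\mathbf G}(\tau)$-orbit of $e$ is open in $\mathfrak g(2)$. So by Lemma 4.2, distinct $C$-orbits in $\mathbf Gx\cap S_\varphi$ give distinct open $P$-orbits in this variety. ∎

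## 6 Subgroups of $\mathbf G=E_8$

### 6.1 The class of $u$

By Lemma 2.2, $\ell(u)$ is an eigenvector of an element of $W$, with eigenvalue of order $m$. By [Sp], $m$ divides one of the degrees $2,8,12,14,18,20,24,30$. Thus
$$p\in\{7,11,13,17,19,29,31,37,41,61\}.$$
Moreover, $\ell(u)$ lies in a maximal such eigenspace. This is unique up to conjugacy, and its dimension is the number of degrees divisible by $m$. Conversely, by Lemma 2.2, non-zero vectors in its reduction modulo $p$ give semirational elements. Let $\Phi_u$ be the root system of $C_{\mathbf G}(u)$.

For $p\ge19$ the eigenspace is a line. It is regular for $m=15,20,30$. For $m=9,18$ its rational span is that of $E_6$, so $\Phi_u=A_2$. For $m=14$ its rational span is that of $A_6$, so $\Phi_u=A_1$. If $d$ is the degree divisible by $m$, then $u^a$ is conjugate to $u$ exactly when $\omega(a)^d=1$. So there is one class of $u$ for $p=19,31$, and there are two for $p=29,37,41,61$.

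For $p\le17$ the eigenspace belongs to a regular element of order $m$, which preserves the parabolic subsystem $\Phi_u$. The possibilities for $\Phi_u\ne\emptyset$ are:

- $4A_1$ and $D_4$, for $m=8$;
- $A_4$, for $m=5$;
- $A_2$, $2A_2$, $D_4$, $D_4A_2$ and $E_6$, for $m=3,6$.

Since $\dim\mathfrak g^u\ge240/p$, the smallest possibilities for $p=17,13,11,7$ are $4A_1$, $2A_2$, $A_4$ and $D_4A_2$. We count the classes in these cases, using the relative Weyl groups [Ho].

For $p=17$ the relative Weyl group is $W(B_4)$, and $u$ comes from a Coxeter eigenline. There are two classes. For $p=11$ and $p=7$ there is again a single eigenline up to conjugacy. Since $-1\in W$ and $-1$ is a non-square, there is one class.

For $p=13$ the centre of the Levi subalgebra is spanned by a second subsystem $2A_2$, and the relative Weyl group is $W(G_2)\wr2$. An eigenvector has coordinates $(a,b)\in\mathbb F_{13}^2$. The remaining roots restrict to multiples of $a$, of $b$, and of $a-\eta b$ with $\eta^6=1$. None vanishes exactly when $ab$ is a non-square. Such pairs form a single orbit under $\mu_6\wr2$, so there is one class.

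Whenever there are two classes, the outer automorphism of $H$ interchanges them.

### 6.2 The possible types

Table 3 gives the $\mathrm{SL}_2$-summands of $\mathfrak g$ for the even orbits with $b_1\le60$. They are the Jordan blocks in characteristic $0$, tabulated in [Lw].

| Orbit | $b_1$ | Summands |
|---|---|---|
| $E_8$ | 8 | $59,47,39,35,27,23,15,3$ |
| $E_8(a_1)$ | 10 | $47,39,35,29,27,23,19,15,11,3$ |
| $E_8(a_2)$ | 12 | $39,35,29,27,23^2,19,17,15,11,7,3$ |
| $E_8(a_3)$ | 14 | $35,29,27^2,23,19^2,17,15,11^2,9,3^2$ |
| $E_8(a_4)$ | 16 | $29,27,23^2,19^2,17,15^3,11^2,9,7,5,3$ |
| $E_8(b_4)$ | 18 | $27,23^2,21,19,17^2,15^2,13,11^3,7^2,5,3^2$ |
| $E_8(a_5)$ | 20 | $23^2,21,19,17,15^3,13^2,11^4,9,7,5,3^3$ |
| $E_8(b_5)$ | 22 | $23,19^2,17^3,15^3,11^3,9^3,7^2,5,3^4$ |
| $E_8(a_6)$ | 24 | $19^2,17,15^3,13^3,11^3,9^3,7^5,5,3^3$ |
| $D_7(a_1)$ | 26 | $19,17^2,15^3,13,11^6,9^3,7^3,5^2,3^4,1$ |
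| $E_8(b_6)$ | 28 | $17,15^3,13^2,11^6,9^3,7^5,5^4,3^4$ |
| $E_6$ | 32 | $23,17^7,15,11,9^7,3,1^{14}$ |
| $E_6(a_1)$ | 34 | $17,15,13^6,11^2,9^7,7,5^7,3,1^8$ |
| $D_5+A_2$ | 34 | $15,13^2,11^7,9^5,7^5,5^5,3^8,1$ |
| $A_6$ | 38 | $13^3,11^5,9^3,7^{13},5^3,3^5,1^6$ |
| $E_8(a_7)$ | 40 | $11^4,9^6,7^{10},5^{10},3^{10}$ |
| $D_5$ | 48 | $15,11^9,9^7,7,5^8,3,1^{21}$ |
| $E_6(a_3)$ | 50 | $11^2,9^8,7^8,5^{15},3^3,1^{14}$ |
| $D_4+A_2$ | 50 | $11,9^6,7^{14},5^7,3^{14},1^8$ |
| $A_4+A_2$ | 54 | $9^3,7^{13},5^{14},3^{18},1^6$ |

*Table 3: Even nilpotent orbits of $E_8$ with $\dim\mathfrak g^e\le60$.*

By Lemma 5.1, $H$ has finite centralizer if and only if $N_p(e)=(248-\dim\mathfrak g^u)/m$. The third column of Table 4 gives the largest possible value of the right side.

Among the orbits in Table 3 with summands of dimension at most $2p-1$, the value $N_p(e)$ is never smaller than this, and equality holds just for the types listed. Orbits with $b_1>60$ cannot contribute. For $p\ge11$ this is because $N_p(e)\ge b_1$. For $p=7$ it is because $\dim\mathfrak g^t\ge80$ and $\dim\mathfrak g^s\ge b_1$.

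| $p$ | $\Phi_u$ | $N_p(e)$ | Types |
|---|---|---|---|
| 61 | $\emptyset$ | 8 | $E_8$ |
| 41 | $\emptyset$ | 12 | $E_8,\ E_8(a_1),\ E_8(a_2)$ |
| 37 | $A_2$ | 13 | none |
| 31 | $\emptyset$ | 16 | $E_8,\ E_8(a_1),\ E_8(a_2),\ E_8(a_3),\ E_8(a_4)$ |
| 29 | $A_1$ | 17 | $E_8(a_1),\ E_8(a_2),\ E_8(a_3),\ E_8(a_4)$ |
| 19 | $A_2$ | 26 | $E_8(a_3),\ E_8(a_4),\ E_8(b_5),\ E_8(a_6)$ |
| 17 | $4A_1$ | 29 | $E_8(a_4),\ E_8(a_5),\ E_8(b_6),\ E_8(a_6)$ |
| 13 | $2A_2$ | 38 | $E_8(a_5),\ E_8(b_6),\ D_5+A_2$ |
| 11 | $A_4$ | 44 | $E_8(a_7)$ |
| 7 | $D_4A_2$ | 70 | $E_8(a_7)$ |

*Table 4: The candidates.*

Galois conjugation reduces the work further. Let $t$ or $s$ be $\tau(\eta^{1/2})$, and put $c_j=\eta^j+\eta^{-j}$. Table 3 gives the following traces on $\mathfrak g$.

| $p$ | Order of $\eta$ | Trace for the first type | Trace for the fourth type |
|---|---|---|---|
| 41 | 21 | $1+c_6$ | |
| 29 | 14 | $1+c_5$ | $-1$ |
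| 19 | 9 | $2+c_4-c_2$ | $-1$ |
| 17 | 9 | $2+c_2-c_1$ | $-1$ |
| 13 | 7 | $1+c_3$ | |

In each case the first trace is a cubic irrationality. Its three conjugates must belong to three different types, none of them the fourth. So if the first type occurs, $\mathrm{Aut}(\mathbb C)$ puts its homomorphisms in bijection with those of the second type, and with those of the third. For the first type we have $\dim\mathfrak g^e=\dim\mathfrak g^u$, so Proposition 5.2 applies.

### 6.3 $H\cong\mathrm{PSL}_2(61)$ and $H\cong\mathrm{PSL}_2(41)$

Proposition 5.2 gives one homomorphism of regular type for each of the two classes of $u$. The outer automorphism interchanges them. So there is one class of subgroups of each listed type, and the normalizer induces no outer automorphism.

### 6.4 $H\cong\mathrm{PSL}_2(31)$

There is one homomorphism of regular type, by Proposition 5.2.

For the other four types $\dim\mathfrak g^t=16$, so $t$ is stable. The slice is a line $e+\mathbb Cv$, where $v$ is the lowest vector of the summand of dimension $29$. Since $\mathbf G_0S_\varphi$ is dense in $\mathfrak g_1$, the invariant of degree $30$ is non-zero on the slice. Its value at $e+zv$ is therefore a non-zero multiple of $z^2$. So the slice contains exactly two conjugates of $\ell(u)$, and the outer automorphism interchanges them.

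For $E_8(a_1)$ and $E_8(a_2)$ we have $C=1$. Thus there are two homomorphisms, giving one class of subgroups with no outer automorphism induced.

The orbits $E_8(a_3)$ and $E_8(a_4)$ are regular in $E_7A_1$ and $D_8$, respectively. In each case the summand of dimension $29$ lies outside the subalgebra, so the central involution of the subgroup negates $v$. There is one homomorphism up to conjugacy, and it is stable under the outer automorphism.

### 6.5 $H\cong\mathrm{PSL}_2(29)$

The subregular orbit $E_8(a_1)$ is Richardson for $A_1$, and $A(e)=1$. Proposition 5.2 gives two homomorphisms, interchanged by the outer automorphism. With their Galois conjugates they give three classes of subgroups.

The type $E_8(a_4)$ occurs in $D_8$, through the module $15\oplus1$. Its slice is a line on which the invariant of degree $14$ is linear. So there is one homomorphism for each class of $u$, and one class of subgroups.

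### 6.6 $H\cong\mathrm{PSL}_2(19)$

The orbit $E_8(a_3)$ is the only one of dimension $234$, so it is Richardson for $A_2$. Here $|A(e)|=2$ and $u$ is rational. Proposition 5.2 gives exactly one homomorphism, necessarily stable under the outer automorphism. Galois conjugation gives three classes.

The type $E_8(a_6)$ is regular in $A_8$, and occurs through a $9$-dimensional module. Its slice is a line on which the invariant of degree $18$ is quadratic. The two resulting points are interchanged by the outer automorphism, so there is one class of subgroups.

### 6.7 $H\cong\mathrm{PSL}_2(17)$

The $16$-dimensional module with reduction $15+1$ gives a subgroup of $D_8$ of type $E_8(a_4)$. By Proposition 5.2 and Galois conjugation, the first three types give exactly three classes of subgroups, all lying in $D_8$.

The type $E_8(a_6)$ occurs in $A_8$, through a $9$-dimensional module. Here $\dim\mathfrak g^t=30$, so $t$ is stable. The weighted diagram has labels $2$ at $\alpha_4$ and $\alpha_7$ only. If $\theta$ is the highest root, then $\mathfrak g(18)$ has roots $\theta$ and $\theta-\alpha_8$. The three roots of $\mathfrak g(16)$ extend $\{\alpha_5,\alpha_6\}$ to a system $A_3$.

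Thus $\mathbf G_0/P=\mathbb P^3$, and $\mathcal H$ is the zero set of two linear forms. By Lemma 5.3 there is at most one homomorphism for each class of $u$. Hence there is one class of subgroups.

### 6.8 $H\cong\mathrm{PSL}_2(13)$

The prime $13$ is $2h+1$ for $G_2$ and $h+1$ for $F_4$. The product of the two embeddings of regular type gives a subgroup of $G_2F_4$. Its type is $E_8(a_5)$, as one sees from the decomposition $\mathfrak g=14\oplus52\oplus(7\otimes26)$.

There is one class of $u$, so by Proposition 5.2 this is the only homomorphism of its type. It is therefore stable under the outer automorphism. Galois conjugation gives three classes.

### 6.9 $H\cong\mathrm{PSL}_2(11)$

The type $E_8(a_7)$ is regular in $A_4A_4$, and occurs through the $5$-dimensional modules. Here $\dim\mathfrak g^t=48$, so $t$ is stable. Since $\mathfrak g(12)=0$, we have $\mathcal H=\mathbf G_0/P$. Lemma 5.3 gives uniqueness.

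### 6.10 $H\cong\mathrm{PSL}_2(7)$

The module $8\oplus7\oplus1$ has reduction $7+5+3+1$. It gives a subgroup of $D_8$ of type $E_8(a_7)$.

To prove uniqueness, let $X$ be the intersection of the orbit of $\ell(u)$ with the full slice $e+\mathfrak g^f$. This is a smooth surface, and we must show that $C$ is transitive on $X^{\mu_3}$.

The Levi subgroup $D_4A_2$ is the centralizer of the cocharacter of the even orbit $A_6$. So the cotangent bundle of the corresponding flag variety resolves the closure of that orbit. By [FJLS], the slice of this closure at $E_8(a_7)$ has type $5G_2$. That is, $C$ permutes its branches transitively, and each branch normalizes to the singularity $c^2=a^3+b^3$. The stabilizer of a branch induces the full group $\mathrm{Sym}(3)$ of diagram automorphisms. The coordinates $a,b,c$ have $*$-weights $2,2,3$, because the symplectic form $da\wedge db/c$ has weight $1$.

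Restrict the Grothendieck–Springer family over the line $\mathbb C\,\ell(u)$ to the slice, and take its affinization. This is a flat $\mathbb G_m$-equivariant deformation of the normalization, with general fibre $X$. So $C$ permutes the components of $X$ transitively. Each has a natural filtration whose associated graded ring is that of the singularity.

On a component preserved by $\mu_3$, lift $a,b,c$ to eigenvectors. The only possible lower-order terms in the equation are then $c$ and $1$. After translating $c$, the equation is $c^2=a^3+b^3+\kappa$. The fixed points have $a=b=0$ and $c=\pm\sqrt\kappa$.

An element of $C$ inducing a transposition has determinant $-1$ on $\langle a,b\rangle$. It preserves the symplectic form, so it negates $c$. Hence $X^{\mu_3}$ is a single $C$-orbit.

This establishes the numbers of classes in Tables 1 and 2.

## 7 Checking overgroups

Let $H$ be in Table 1, and suppose that it lies in a maximal closed subgroup $\mathbf X$ of positive dimension. These are listed in [LS3]. Since $H$ has finite centralizer, $\mathbf X$ is not parabolic. Since $p\ge13$, the group $H$ lies in $\mathbf X^\circ$, and it projects non-trivially to every simple factor. A non-trivial representation of $\mathrm{SL}_2(p)$ has dimension at least $6$. This leaves $\mathbf X^\circ=A_8$, $D_8$, $D_4D_4\le D_8$ or $G_2F_4$.

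In $A_8$ the natural module must be irreducible. In $D_8$ it must be a sum of distinct orthogonal irreducible modules. The character degrees of $\mathrm{SL}_2(p)$ leave only the modules used in Section 6, which give types in Table 2.

Only $p=13$ is possible in $G_2F_4$. This group has trivial centre and is self-normalizing. It does not contain $\mathrm{PGL}_2(13)$, because the elements of order $13$ in $\mathrm{PSL}_2(13)<G_2$ are not rational.

The centralizer of a non-identity element has maximal rank, so it follows that $C_{\mathbf G}(H)=1$. By Section 6, $N_{\mathbf G}(H)$ is then the group shown in Table 1, and we have proved that it is Lie primitive.

By [Bo, LS1], a finite overgroup is almost simple, or lies in $2^{5+10}.\mathrm{SL}_5(2)$, $5^3.\mathrm{SL}_3(5)$ or $(\mathrm{Alt}(5)\times\mathrm{Alt}(6)).2^2$. None of these three contains $H$. Among the simple subgroups listed in [LS2], the only proper containment of a group $H$ from Table 1 is $\mathrm{PSL}_2(13)<G_2(3)$. Elements of order $7$ are rational in $G_2(3)$, whereas ours have trace $1+c_3$. So $N_{\mathbf G}(H)$ is maximal, and Theorem 1.1 is proved.

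*Proof of Corollary 1.2.* Larsen's correspondence transfers these classes to characteristic $r$, and it respects Lie primitivity (see [Cr1, Section 3.3]).

The homomorphisms in question are distinguished by the cubic traces of Section 6.2, together with the class of $u$ when $p=29$. The Frobenius map $F_q$ sends the class of a semisimple element to that of its $q$th power. So it fixes the class of one of these homomorphisms exactly under the stated condition.

The centralizer is trivial. By Lang's theorem, each of the three classes of subgroups then gives one class in $E_8(q)$, and the whole normalizer $N$ lies in $E_8(q)$.

By the minimality of $q$, no subfield subgroup contains $N$. Other overgroups of Lie type in characteristic $r$ are excluded by [Cr4, Theorem 1.1], together with Dickson's list of the subgroups of $\mathrm{PSL}_2(r^a)$. For $r\ge7$, the remaining overgroups are excluded by [LS1, LS2] as above. ∎
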